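\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\A}{\mathcal{A}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\U}{\mathbb{U}}
\newcommand{\gm}{g_{\min}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\df}{def}

\begin{document}

\title{Curves of minimal genus on abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A family of $n$-dimensional abelian varieties generated by curves of genus $g>n$ has at most $g+n-1$ moduli. We prove this bound and show that it is attained only by Prym varieties of double covers and of covers of elliptic curves. The proof restricts the infinitesimal period relations to a canonical divisor. We go on to:
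\begin{itemize}
\item Classify the curves of minimal genus on very general abelian fourfolds and fivefolds, and improve Pirola's lower bound in every dimension $n\geq 6$
\item Determine the minimal genus for very general Prym varieties
\item Show that the minimal genus is $6$ for a very general product of two abelian surfaces, and $7$ along all but finitely many isogeny classes of Mumford curves
\end{itemize}
The appendix contains the two estimates of Castelnuovo type that we need.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The minimal genus}

All varieties are complex, and curves are smooth, connected and projective. A morphism $f\colon C\to A$ from a curve to an abelian variety is \textit{generating} if the induced homomorphism $J(C)\to A$ is surjective. The \textit{minimal genus} $\gm(A)$ is the least genus of a generating curve. It depends only on the isogeny class of $A$, and it equals $\dim A$ exactly when $A$ is isogenous to a Jacobian. We write $\A_n$ for a moduli space of $n$-dimensional abelian varieties with a polarization of fixed type.

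After Jacobians, the first examples come from double covers. Let $C\to C'$ be a double cover with involution $\sigma$, branched at $r$ points of a curve of genus $\gamma\geq 1$. The \textit{Abel--Prym map} $x\mapsto x-\sigma(x)$ generates the Prym variety. The genus of $C$ and the dimension of the Prym variety are
$$g=2\gamma-1+\tfrac r2,\qquad n=\gamma-1+\tfrac r2 .$$
We say that a generating map $f\colon C\to A$ is \textit{of Prym type} if $f^*H^0(\Omega^1_A)$ is the whole $(-1)$-eigenspace of an involution of $C$. In that case $2f$ is, up to translation, the Abel--Prym map followed by an isogeny.

In \cite{Pi}, Pirola proves that a very general $A\in\A_n$ with $n\geq 4$ satisfies
\begin{equation}\label{pirola}
\gm(A)\geq \frac{n(n-1)}{2}+1 .
\end{equation}
Equality holds for $n=4$ and $n=5$, see Bardelli, Ciliberto and Verra \cite{BCV}, because the Prym maps for $(\gamma,r)=(3,4)$ and $(6,0)$ are dominant \cite{BCV,NR,Be}. To our knowledge, it has remained open whether any other curve attains (\ref{pirola}), in these dimensions or in higher ones. We show in Section \ref{general} that none does:

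\begin{theorem}\label{thmgeneral}
Let $A\in\A_n$ be very general, where $n\geq 4$, and let $f\colon C\to A$ be a nonconstant map from a curve of genus
$$g<\frac{n(n+1)}{2}-2 .$$
Then $f$ is of Prym type, and one of the following holds:
\begin{enumerate}[label=(\roman*)]
\item $n=4$, $g=7$, and $C$ is a double cover of a genus $3$ curve branched at $4$ points.
\item $n=5$, $g=11$, and $C$ is an \'etale double cover of a genus $6$ curve.
\end{enumerate}
\end{theorem}

In particular, a very general abelian fivefold contains no curve of geometric genus $12$. For sixfolds, the lower bound rises from $16$ to $19$.

The source of Theorem \ref{thmgeneral} is a statement about arbitrary families. Double covers of type $(\gamma,r)$ have $3\gamma-3+r=g+n-1$ moduli. In Section \ref{bound} we prove that this number is maximal, and that it characterizes Prym varieties:

\begin{theorem}\label{thmbound}
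Let $Z\subset\A_n$ be an irreducible subvariety, let $A\in Z$ be very general, and let $f\colon C\to A$ be a generating map from a curve of genus $g>n$. Then
$$\dim Z\leq g+n-1 .$$
If equality holds, then either $f$ is of Prym type, or $g=n+1$ and $C$ covers an elliptic curve.
\end{theorem}

For $Z=\A_n$, the inequality is (\ref{pirola}). For the Jacobian locus, it is Marcucci's theorem that no genus between $n$ and $2n-2$ occurs, endpoints excluded \cite{Ma}. Genus bounds on very general \'etale Prym varieties were studied by Naranjo and Pirola \cite{NP}, and the number of moduli of Jacobians with extra endomorphisms by Ciliberto, van der Geer and Teixidor i Bigas \cite{CGT}.

The Prym map is generically finite in the following cases \cite{Be,MP}:
\begin{equation}\label{range}
r=0,\ \gamma\geq 6;\qquad r=2,\ \gamma\geq 5;\qquad r=4,\ \gamma\geq 3;\qquad r\geq 6,\ \gamma\geq 1.
\end{equation}

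\begin{corollary}\label{corprym}
Let $P$ be the Prym variety of a very general double cover in the range (\ref{range}), and assume that $\dim P\geq 4$. Then $\gm(P)=2\gamma-1+\frac r2$. If $\gamma\geq 2$, every generating curve of this genus is of Prym type, with the same $\gamma$ and $r$.
\end{corollary}

\subsection{Special abelian fourfolds}

The problem of computing $\gm$ is taken up in the recent list \cite[\S 5]{list}. Two families of fourfolds appear there: products of two abelian surfaces, and the fourfolds with no extra endomorphisms parametrized by Mumford's Shimura curves \cite{Mu}. We treat them in Sections \ref{products} and \ref{mumford}.

\begin{theorem}\label{thmproduct}
If $(A_1,A_2)$ is a very general pair of polarized abelian surfaces, then $\gm(A_1\times A_2)=6$.
\end{theorem}

\begin{theorem}\label{thmmumford}
Apart from finitely many isogeny classes of Mumford curves, the very general fourfold $A$ on a Mumford curve satisfies $\gm(A)=7$.
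\end{theorem}

Exceptions do occur, since some Mumford curves lie in the Torelli locus \cite{BHPS}. Our proof does not produce the list of exceptions. We leave the following questions open:
\begin{itemize}
\item[]\textbf{Question 1:} Which Mumford curves are exceptional, and do the values $5$ and $6$ occur?
\item[]\textbf{Question 2:} What is the minimal genus for a very general abelian sixfold? It is at least $19$ by Theorem \ref{thmgeneral} and at most $46$ by \cite{ADFIO}.
\end{itemize}

\subsection{Geometry of the bound}

A generating map gives an isogeny $J(C)\sim A\times B$, and hence a splitting
$$H^0(K_C)=V\oplus U$$
into forms coming from $A$ and from $B$. The deformations of $C$ which keep the splitting form the fiber product of the Torelli map with a Hecke translate of $\A_n\times\A_{g-n}$. Its expected dimension $3g-3-n(g-n)$ is usually negative, so the question is how large the excess can be. The tangent space of the fiber product is the annihilator of $V\cdot U\subset H^0(K_C^2)$.

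We restrict this product to the divisor of a general form in $V$, which is a hyperplane section for the \textit{Gauss map} $C\to\pr(V^*)$. If the Gauss map is birational, the points of the divisor are in uniform position, and this forces $V\cdot U$ to be large. Otherwise, the quadrics in $V$ see at most half of the points, which leaves little room for $A$ to move. Prym varieties are the case where they see exactly half.

\subsection{Outline of the paper}
\begin{itemize}
\item Section \ref{deformations} collects what we need about deformations of generating curves.
\item Theorem \ref{thmbound} and Corollary \ref{corprym} are proved in Section \ref{bound}.
\item In Section \ref{general} we sharpen the estimates for $Z=\A_n$ and obtain Theorem \ref{thmgeneral}.
\item Sections \ref{products} and \ref{mumford} deal with products of surfaces and with Mumford curves.
\item Appendix \ref{castelnuovo} bounds products of linear systems on a general hyperplane section. It is independent of the rest of the paper.
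\end{itemize}

\section{Deformations of a generating curve}\label{deformations}

We add a level structure, so that $\A_n$ is smooth and carries a universal family. For subspaces $X$, $Y$ of sections of line bundles, $X\cdot Y$ denotes the span of the products. We write $K=K_C$.

\subsection{The period relations}

\begin{lemma}\label{spread}
Let $Z\subset \A_n$ be irreducible and let $A\in Z$ be very general. Every map $f\colon C\to A$ from a curve of genus $g\geq 2$ extends to a holomorphic family of maps $f_t\colon C_t\to A_t$ over an open ball $S\subset Z$ containing $A$.
\end{lemma}

\begin{proof}
Maps from curves to members of $Z$ are parametrized by countably many algebraic varieties over $Z$. After stratifying, we may take these to be smooth and irreducible. By generic smoothness, each of them is empty or smooth over some dense open subset of the smooth locus of $Z$. If $A$ lies in all these open subsets, there is a local section through $f$.
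\end{proof}

Assume that $f$ is generating. Let $\V=f^*H^1(A,\Q)$, and let $\U\subset H^1(C,\Q)$ be its orthogonal complement for the intersection form. The splitting $H^1(C_t,\Q)=\V\oplus\U$ is flat over $S$, and it is a splitting of Hodge structures for every $t$. Its $(1,0)$-part is
$$H^0(K)=V\oplus U,\qquad \dim V=n,\qquad \dim U=u=g-n .$$
The summand $\U$ is the first cohomology of a quotient $B_t$ of $J(C_t)$.

Let $T$ be the tangent space of $S$ at a point. By the Kodaira--Spencer map and Serre duality, each $\xi\in T$ defines a linear form on $H^0(K^2)$.

\begin{lemma}\label{ivhs}
At every point of $S$, each $\xi\in T$ vanishes on $V\cdot U$. If $\xi$ also vanishes on $V\cdot V$, then $\xi=0$.
\end{lemma}

\begin{proof}
Up to a universal constant, $\xi(\alpha\beta)$ is the intersection number $\langle\nabla_\xi\alpha,\beta\rangle$, where $\nabla$ is the Gauss--Manin connection. For a section $\alpha$ of $V$, the class $\nabla_\xi\alpha$ lies in $\V_\C$, which is orthogonal to $U$. Since $V$ is Lagrangian in $\V_\C$, the vanishing of $\xi$ on $V\cdot V$ means that $\nabla_\xi V\subset V$. The period map of $S\subset\A_n$ is an immersion, so this gives $\xi=0$.
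\end{proof}

We may therefore view $T$ as a subspace of $H^0(K^2)^*$. In particular, the image of $S$ in $\M_g$ has dimension $\dim Z$.

\subsection{Curves in a fixed abelian variety}

The next lemma is a form of an observation of Arbarello and Cornalba \cite{AC}. Let $\mathcal C\to S'$ be a family of curves over a ball, and let $F\colon\mathcal C\to B$ be a holomorphic map to a fixed abelian variety. For $\xi\in T_tS'$ and $c\in T_0B$, put
$$w(\xi,c)=(F_*\tilde\xi+c)\wedge dF_t\ \in\ {\textstyle\bigwedge^2}T_0B\otimes H^0(K_{C_t}),$$
where $\tilde\xi$ is a local lift of $\xi$ along $C_t$. Two lifts differ by a vertical field, so $w$ is well defined. It can also be computed with a meromorphic lift.

\begin{lemma}\label{ac}
Assume that the Kodaira--Spencer maps are injective and that each $F_t$ is birational onto its image. For $t$ in a dense open subset of $S'$, we have $w(\xi,c)\neq 0$ whenever $\xi\neq 0$.
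\end{lemma}

\begin{proof}
The kernel of the bundle map $w$ is a subbundle over the dense open set where the rank is maximal. Suppose that it contains a vector with $\xi\neq 0$. Extend this vector to a local section of the kernel, and integrate to get a disc $\tau\mapsto(t(\tau),b(\tau))$ in $S'\times B$. On the family over the disc, the differential of $F+b$ has rank at most one. The irreducible curves $F_{t(\tau)}(C_{t(\tau)})+b(\tau)$ therefore coincide for small $\tau$. Their normalizations $C_{t(\tau)}$ are then isomorphic, although the Kodaira--Spencer class is nonzero.
\end{proof}

Being birational onto the image is an open condition in a family of maps from curves. When it fails, we count branch points. The curves of genus $g$ admitting a map of degree $e\geq 2$ onto a curve of genus $\gamma\geq 2$ have at most
\begin{equation}\label{hurwitz}
(3\gamma-3)+\bigl(2g-2-e(2\gamma-2)\bigr)=2g-2-(2e-3)(\gamma-1)
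\end{equation}
moduli.

\section{The bound on the number of moduli}\label{bound}

In this section, we prove Theorem \ref{thmbound}. If $n\leq 2$, then $\dim Z<2n\leq g+n-1$. We may thus assume that $n\geq 3$ and $u\geq 1$. We work at an arbitrary point of the ball $S$ of Lemma \ref{spread}.

\subsection{Restriction to a canonical divisor}

Let $G$ be the base divisor of $V$, of degree $z$. Let $\delta$ be the degree of the Gauss map $C\to\pr(V^*)$ onto its image. A general $\omega\in V$ has divisor $G+D$, where $D$ is reduced, disjoint from $G$, and of degree
$$d=2g-2-z .$$
The divisor $D$ consists of $d/\delta$ fibers of the Gauss map. A subscript $D$ denotes the image of a space of sections under restriction to $D$, so that $\dim V_D=n-1$. Define
$$T_\omega=\{\xi\in T\mid \xi(\omega V)=0\},\qquad m=\dim T_\omega .$$
Then $m\geq\dim Z-n$, and our aim is to show that $m\leq g-1$.

\begin{lemma}\label{restrict}
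Let $Y\subset U$ be a subspace, chosen independently of $\omega$.
\begin{enumerate}[label=(\roman*)]
\item We have $m+\dim V_DY_D\leq\dim\,(V_D^2+V_DY_D)\leq d-1$.
\item We have $\dim Y_D\geq\dim Y-z/2$ and $\dim Y_D\geq\min(\dim Y,2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The space $V\cdot H^0(K)$ lies in $H^0(K^2(-G))$, and the kernel of the restriction of $H^0(K^2(-G))$ to $D$ is $\omega H^0(K)=\omega V\oplus\omega U$. Each $\xi\in T_\omega$ vanishes on this kernel. It therefore descends to a linear form on $V_D^2+V_DY_D$. By Lemma \ref{ivhs}, this form vanishes on $V_DY_D$ and determines $\xi$. This gives the first inequality in (i). The second follows from the relation
\begin{equation}\label{residue}
\sum_{p\in D}\Res_p\frac q\omega=0,\qquad q\in H^0(K^2(-G)).
\end{equation}

If $\eta\in Y$ vanishes on $D$, then $\eta/\omega\in H^0(\mathcal O(G))$. Since $\omega\notin Y$, such forms span a space of dimension at most $h^0(G)-1$, which is at most $z/2$ by Clifford's theorem. Finally, $D$ contains a general pair of points of $C$, because $n\geq 3$.
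\end{proof}

\begin{proposition}\label{ineq}
We have $m\leq g-1$. If equality holds, then $z=0$ and $\delta\leq 2$. If moreover $\delta=1$, then $\dim V_DU_D=g-2$.
\end{proposition}

\begin{proof}
Fix $v_0\in V$ with no zero on $D$. The elements of $V_D^2/v_0^2$ are functions on $D$ which are constant on the fibers of the Gauss map. Taking $Y=0$ in Lemma \ref{restrict}, we find
\begin{equation}\label{degreebound}
m\leq\dim V_D^2\leq\frac{2g-2-z}{\delta}.
\end{equation}
This proves the proposition when $\delta\geq 2$.

Let $\delta=1$. Since $\dim V_DU_D<d$, Lemmas \ref{product} and \ref{restrict}(ii) give
$$\dim V_DU_D\geq\dim U_D+n-2\geq g-2-\frac z2 .$$
By Lemma \ref{restrict}(i), we obtain $m\leq d-1-\dim V_DU_D\leq g-1-z/2$.
\end{proof}

\subsection{The case of equality}

For the next three propositions, assume that $\dim Z=g+n-1$. At every point of $S$, we then have $m=g-1=\dim T-n$, $z=0$ and $\delta\leq 2$.

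\begin{proposition}\label{deltatwo}
If $\delta=2$, then $f$ is of Prym type.
\end{proposition}

\begin{proof}
Let $\sigma$ be the involution of the Gauss map. Ratios of forms in $V$ are invariant, so there is a rational function $\chi$ with $\sigma^*v=\chi v$ for all $v\in V$. The divisor $D$ of $\omega$ is invariant, hence $\chi=\pm1$.

Both inequalities in (\ref{degreebound}) are equalities. Thus $V_D^2/v_0^2$ is the space of all invariant functions on $D$. In particular, there is $q\in V\cdot V$ which is nonzero on exactly one fiber in $D$. If $\chi=1$, the form $q/\omega$ has two equal nonzero residues and no other poles. This contradicts (\ref{residue}), so $\chi=-1$.

The involution preserves $\V$, and hence $U$. Let $U^-$ be the anti-invariant part of $U$. The elements of $V_DU^-_D/v_0^2$ are invariant functions, so $V_DU^-_D\subset V_D^2$. As $m=\dim V_D^2$, Lemma \ref{restrict}(i) gives $V_DU_D^-=0$. Part (ii) then gives $U^-=0$.
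\end{proof}

\begin{proposition}\label{basepoint}
If $\delta=1$ and $u\geq 2$, then $T$ is the full annihilator of $V\cdot U$, and $U$ has a base point.
\end{proposition}

\begin{proof}
Since $m=\dim T-n$, the map $T\to V^*$ sending $\xi$ to $\xi(\omega\,\cdot)$ is surjective. Hence $\omega V$ meets $V\cdot U$ only in zero, and the kernel of $V\cdot U\to V_DU_D$ is $\omega U$. We obtain
$$\dim V\cdot U=u+g-2=n+2u-2 .$$
The annihilator of $V\cdot U$ thus has dimension $g+n-1$, and it equals $T$.

We have $\dim U_D=u$. Apply Lemma \ref{quadrics} to $V$ and $U$, with $s=n-1$ and $\kappa=n-2$. Since $d-u+2>2n-3$, it gives $\dim V_D^2\leq 2n-3$. Together with $g-1=m\leq\dim V_D^2$, this shows that
\begin{equation}\label{nu}
n\geq u+2 .
\end{equation}

Suppose that $U$ has no base point. We exchange the roles of $U$ and $V$. Let $E$ be the divisor of a general $\eta\in U$. Only the multiples of $\eta$ vanish on $E$, so $\dim V_E=n$. As $\eta V$ restricts to zero,
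\begin{equation}\label{small}
n\leq\dim U_EV_E\leq 2u-2 .
\end{equation}
By (\ref{nu}), it follows that $u\geq 4$.

Let $\pi\colon C\to C'$ be the map onto the normalization of the image of $C$ in $\pr(U^*)$. Denote the degree of $\pi$ by $\epsilon$, and the degree of the image curve by $e=(2g-2)/\epsilon$. If $\epsilon=1$, Lemma \ref{product} gives $\dim U_EV_E\geq n+u-2$, which contradicts (\ref{nu}) and (\ref{small}). So $\epsilon\geq 2$.

Let $r_1\geq r_2\geq\cdots$ be the successive ranks of $V$ on the fibers of $\pi$ in $E$, as in Appendix \ref{castelnuovo}. Their sum is $n>2$, and $r_1\geq 2$ because $\delta=1$. Lemma \ref{product} and (\ref{small}) give
$$(u-1)r_1+r_2+\dots+r_{e-u+2}\leq 2u-2 .$$
Hence $r_1=2$. Then $r_2>0$, which forces $e=u-1$. The image of $C$ is therefore a rational normal curve, and
$$C'=\pr^1,\qquad K=\pi^*\mathcal O(u-1),\qquad \epsilon=\frac{2g-2}{u-1}>4 .$$

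Let $\Phi$ be a general fiber of $\pi$, and identify $H^0(K)$ with the space of functions $H^0(\mathcal O((u-1)\Phi))$. On $\Phi$, the space $V$ has rank $2$ and $U$ has rank $1$. So $H^0(K)$ spans a vector space $W$ of dimension at most $3$ over the field $k=\C(\pr^1)$. By Riemann--Roch, we also have $h^0(\Phi)\geq\epsilon-2\geq 3$.

The $k$-span $W_1$ of $H^0(\mathcal O(\Phi))$ thus strictly contains $k$. Since $u-1\geq3$, we have $W_1\subset W_1^2\subset W_1^3\subset W$. It follows that $W_1^2=W_1^3$, so $L=W_1^2$ is a field of degree $2$ or $3$ over $k$.
\begin{itemize}
\item If the degree is $3$, then $L=W$ contains all ratios of forms in $V$. These generate $\C(C)$, so $\epsilon=3$.
\item If the degree is $2$, then $\epsilon$ is even, so $h^0(\Phi)\geq 4$. But $H^0(\mathcal O(\Phi))\subset L$ is the space of sections of a divisor of degree $2$ on the curve with function field $L$.
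\end{itemize}
Both cases are impossible.
\end{proof}

\begin{proposition}\label{deltaone}
If $\delta=1$, then $u=1$.
\end{proposition}

\begin{proof}
Suppose that $u\geq 2$. After shrinking $S$, we have $\delta=1$ at all of its points. By Proposition \ref{basepoint}, we can pass to a smaller ball over which $U$ has a base point $p_t$ depending holomorphically on $t$. Evaluation at $p_t$, in a local coordinate, is a nonzero linear form $\xi_t$ on $H^0(K^2)$ which vanishes on $U\cdot H^0(K)$. By the same proposition, $\xi_t$ is a vector field on $S$.

Along an integral disc of this field, the Hodge structure $\U$ is constant. Choosing a section, we get a family of maps $F_t\colon C_t\to B$ to a fixed abelian variety. The class $\xi_t$ lies in the kernel of $H^1(T_{C_t})\to H^1(T_{C_t}(p_t))$. It therefore has a lift $\tilde\xi$ along all of $C_t$, whose only singularity is a simple pole at $p_t$ in the vertical direction. Since $dF_t$ vanishes at $p_t$, the vector-valued function $F_*\tilde\xi$ is holomorphic, and hence constant. So $w(\xi_t,-F_*\tilde\xi)=0$ at every point of the disc. By Lemma \ref{ac}, no $F_t$ is birational onto its image.

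Thus, for every $t\in S$, the space $U$ is pulled back by a map of some degree $e\geq 2$ onto a curve of some genus $\gamma\geq u$. At a very general $t$, the count (\ref{hurwitz}) gives
$$2g-2-(u-1)=\dim S\leq 2g-2-(2e-3)(\gamma-1).$$
Hence $e=2$ and $\gamma=u$. Then $U$ is the invariant part of $H^0(K)$ under an involution and $V$ is the anti-invariant part, which contradicts $\delta=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmbound}]
The inequality follows from Proposition \ref{ineq}. In the case of equality, Propositions \ref{deltatwo} and \ref{deltaone} show that $f$ is of Prym type or $u=1$. If $u=1$, then $C$ covers the elliptic curve $B$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corprym}]
The Prym locus has dimension $3\gamma-3+r$. Its very general member is not isogenous to a Jacobian: for $r=0$ this follows by counting dimensions, and for $r>0$ it is \cite[Theorem 1.2]{MP}. Theorem \ref{thmbound} now gives $g\geq 2\gamma-1+\frac r2$, and the Abel--Prym map attains this value. For any generating curve of this genus we have $g-n=\gamma$, so the last assertion follows from the case of equality.
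\end{proof}

\section{Very general abelian varieties}\label{general}

For $Z=\A_n$, no quadric contains the hyperplane section $D$. This allows us to improve each of the estimates above.

\begin{proof}[Proof of Theorem \ref{thmgeneral}]
Since $A$ is simple, $f$ is generating. Since $\dim\A_n>3n-3$, we have $g>n$. Put $N=n(n-1)/2$. Theorem \ref{thmbound} and the hypothesis give
\begin{equation}\label{window}
N+1\leq g<N+n-2 .
\end{equation}
We use the notation of Section \ref{bound}. From $N\leq m\leq\dim V_D^2\leq\dim\Sym^2V_D=N$, we obtain
$$m=\dim V_D^2=N .$$

\textbf{Case 1 ($\delta=1$):} Write $y=\dim U_D$ and $\dim V_DU_D=y+\kappa$. As $u\geq 3$, Lemma \ref{restrict} gives $y\geq 2$, $y\geq u-z/2$ and
\begin{equation}\label{caseone}
d-1\geq N+y+\kappa .
\end{equation}
In particular, $d-y+2\geq N$. By Lemma \ref{quadrics} with $s=n-1$, the equality $\dim V_D^2=N$ is only possible if $2s-2-\kappa\leq 1$, that is, $\kappa\geq 2n-5$. Now (\ref{caseone}) yields
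$$2g-3-z\geq N+\Bigl(g-n-\frac z2\Bigr)+2n-5 .$$
So $g\geq N+n-2$, contrary to (\ref{window}).

\textbf{Case 2 ($\delta\geq 3$):} By (\ref{degreebound}), we have $g\geq\frac32N+1\geq N+n-2$, again contrary to (\ref{window}).

\textbf{Case 3 ($\delta=2$):} Let $\sigma$ be the involution of the Gauss map, and let $\gamma$ be the genus of $C/\sigma$. If $f+f\circ\sigma$ is nonconstant, then $C/\sigma$ generates $A$. The lower bound in (\ref{window}) holds for every generating curve, so $g\geq 2\gamma-1\geq 2N+1$, which is too large. Hence $V$ is anti-invariant.

Let $U^-$ be the anti-invariant part of $U$. By Riemann--Hurwitz,
$$n+\dim U^-=g-\gamma\geq\frac{g-1}{2}.$$
Suppose that $U^-\neq 0$. After division by $v_0^2$, the space $V_D^2+V_DU_D^-$ consists of invariant functions on $D$. Lemma \ref{restrict}(i) thus gives $d/2\geq N+\dim V_DU_D^-$. Using Lemmas \ref{product} and \ref{restrict}(ii), we find
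$$g-1-\frac z2\geq N+(n-2)+\dim U^--\frac z2\geq N-2+\frac{g-1}{2}-\frac z2 .$$
Therefore $g\geq 2N-3\geq N+n-2$, contrary to (\ref{window}).

We conclude that $U^-=0$, so $f$ is of Prym type and $g\leq 2n+1$. Combined with (\ref{window}), this leaves $(n,g)=(4,7)$ and $(5,11)$. The quotient curve has genus $g-n$, which determines the number of branch points.
\end{proof}

\section{Products of two abelian surfaces}\label{products}

\begin{proof}[Proof of Theorem \ref{thmproduct}]
Up to isogeny, $A_1$ and $A_2$ are the Jacobians of two very general curves of genus $2$. Write these as double covers of $\pr^1$ with exactly three common branch points. Their normalized fiber product is a connected $(\mathbb Z/2)^2$-cover of $\pr^1$ with $9$ branch points. It has genus $6$ and generates $A_1\times A_2$.

Suppose that there is a generating curve of genus $g\in\{4,5\}$. By Lemma \ref{spread}, it moves over a ball $S$ of dimension $6$ in $\A_2\times\A_2$. The surfaces $A_1$, $A_2$ are simple and not isogenous, so we have an orthogonal splitting
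$$H^0(K)=V_1\oplus V_2\oplus U$$
over $S$. Let $f_i\colon C_t\to A_{i,t}$ be the two projections.

\textbf{Step 1: The maps $f_i$ are never birational onto their images.} Suppose that $f_1$ is birational on an open subset of $S$. Let $T_1\subset T$ be the $3$-dimensional space of directions along which $A_1$ is constant, and apply Lemma \ref{ac} to the corresponding slice of $S$. The map $c\mapsto w(0,c)$ is injective, with image $V_1$. At a general point, $w$ therefore embeds $T_1\oplus T_0A_1$ into $H^0(K)$. Its image vanishes on the base divisor of $V_1$. Hence $g=5$, and $V_1$ has no base point.

By the base point free pencil trick, $V_1\cdot H^0(K)$ has dimension $9$. Its annihilator in $H^0(K^2)^*$ has dimension $3$, and so it equals $T_1$. We describe this space with a residue cubic, as in Donagi and Markman \cite{DM}. Choose a basis $\omega_1,\omega_2$ of $V_1$ such that $\omega_1$ has simple zeros. For $\alpha\in H^0(K)$, put
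$$\xi_\alpha(q)=\sum_{\omega_1(p)=0}\Res_p\frac{\alpha q}{\omega_1\omega_2},\qquad q\in H^0(K^2).$$
This form vanishes on $\omega_1H^0(K)$ and, by the residue theorem, on $\omega_2H^0(K)$. So $\xi_\alpha\in T_1$. The residues of $q/\omega_1$ are subject only to the condition that their sum is zero. Thus $\xi_\alpha=0$ precisely when $\alpha/\omega_2$ is constant on the zeros of $\omega_1$, that is, when $\alpha\in V_1$.

Let $\eta$ span $U$. For $v,v'\in V_2$, Lemma \ref{ivhs} gives
$$\xi_\eta(vv')=\xi_v(\eta v')=0 .$$
So the nonzero vector $\xi_\eta\in T_1$ vanishes on $V\cdot V$, where $V=V_1\oplus V_2$. This contradicts Lemma \ref{ivhs}.

\textbf{Step 2: The covers have too few moduli.} Let $t\in S$ be very general. By Step 1, each $f_i$ factors through a map of degree $e\geq2$ onto a curve of genus $\gamma\geq 2$. The number (\ref{hurwitz}) must be at least $6$, so $g=5$, $e=2$ and $\gamma\in\{2,3\}$. If $\gamma=3$, the cover is \'etale and its base has a nonsimple Jacobian. Such covers have only $4$ moduli.

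Hence there are involutions $\sigma_1,\sigma_2$ of $C_t$ such that $\sigma_i$ acts by $1$ on $V_i$ and by $-1$ on the other two summands. They commute on cohomology, and therefore generate a group $(\mathbb Z/2)^2$ with no invariant forms. So $C_t$ is a Galois cover of $\pr^1$ with $8$ branch points. These covers have $5$ moduli, while $\dim S=6$.
\end{proof}

\section{Mumford curves}\label{mumford}

A \textit{Mumford curve} is a special curve in $\A_4$ whose algebraic monodromy group $H\subset\Sp(\V)$ is almost simple over $\Q$ and has complexified Lie algebra $\mathfrak h=\mathfrak{sl}_2^{\oplus3}$, acting on $\V_\C=\C^2\otimes\C^2\otimes\C^2$ \cite{Mu}. It is uniformized by a half-plane $X_H\subset\HH_4$ in the Siegel space. The pair $(\V,H)$ determines $X_H$ up to complex conjugation. To prove Theorem \ref{thmmumford}, it is therefore enough to show that the exceptional pairs fall into finitely many isomorphism classes.

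A Mumford curve has too few moduli for the estimates of Section \ref{bound} to apply directly. We will show instead that, with finitely many exceptions, a generating curve of genus at most $6$ would deform to a general fourfold.

\subsection{Monodromy groups}

Let $Z\subset\A_g$ be a closed irreducible subvariety, and let $\tilde Z$ be a \textit{branch} of $Z$, that is, an analytic component of its preimage in $\HH_g$. The connected algebraic monodromy group $N_Z$ is a semisimple normal subgroup of the generic Mumford--Tate group \cite{An}. The branch lies in one orbit $X_Z$ of $N_Z(\R)^+$, and the image of $X_Z$ is the smallest weakly special subvariety containing $Z$ \cite{Mo}. An inclusion of branches gives an inclusion of monodromy groups. Put
$$\df(Z)=\dim X_Z-\dim Z .$$
We use the finiteness theorem for weakly optimal subvarieties of Daw and Ren \cite[Proposition 6.3]{DR}, which is unconditional by the Ax--Schanuel theorem of Mok, Pila and Tsimerman \cite{MPT}. We need it in the following form.

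\begin{theorem}\label{zp}
Let $\mathcal T\subset\A_g$ be a closed subvariety. There is a finite set $\Sigma$ of $\Q$-subgroups of $\Sp_{2g}$ with the following property. Every closed irreducible $Z\subset\mathc T$ is contained in a closed irreducible $Y\subset\mathcal T$ such that $\df(Y)\leq\df(Z)$ and $N_Y$ is conjugate over $\Q$ to a member of $\Sigma$.
\end{theorem}

\begin{lemma}\label{lie}
Let $\U$ be a rational symplectic space, and let $N\subset\Sp(\V\oplus\U)$ be a connected semisimple group containing $H\times1$. Then either $N$ contains $\Sp(\V)\times 1$, or $N$ preserves $\V$ and acts on it through $H$.
\end{lemma}

\begin{proof}
We work over $\C$. The three summands in
$$\mathfrak{sp}(\V\oplus\U)=\Sym^2\V\oplus(\V\otimes\U)\oplus\Sym^2\U$$
have no irreducible $\mathfrak h$-constituent in common. The Lie algebra of $N$ thus has the form $\mathfrak n_1\oplus(\V\otimes\U_0)\oplus\mathfrak n_2$ for a subspace $\U_0\subset\U$. Since $\Sym^2\V$ is the sum of $\mathfrak h$ and an irreducible module of dimension $27$, the algebra $\mathfrak n_1$ is $\mathfrak{sp}(\V)$ or $\mathfrak h$.

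Assume that $\mathfrak n_1=\mathfrak h$. The component of $[v\otimes a,v'\otimes a']$ in $\Sym^2\V$ is $\langle a,a'\rangle vv'$, up to a nonzero constant. So $\U_0$ is isotropic, and $\V\otimes\U_0$ lies in the radical of the trace form on the Lie algebra of $N$. By semisimplicity, $\U_0=0$.
\end{proof}

\subsection{Deforming away from the Mumford curve}

\begin{proof}[Proof of Theorem \ref{thmmumford}]
Isogeny classes are dense in $\A_4$, and the Prym map for $(\gamma,r)=(3,4)$ is dominant. Every abelian fourfold is therefore isogenous to such a Prym variety and has $\gm\leq 7$.

Fix $g\in\{4,5,6\}$, and let $\mathcal T\subset\A_g$ be the closure of the Torelli locus. Suppose that the very general point of a Mumford curve is generated by a curve of genus $g$. We obtain a rational symplectic splitting $\Q^{2g}=\V\oplus\U$, and with it an embedding $\HH_4\times\HH_{g-4}\subset\HH_g$. Call a closed irreducible $Z\subset\mathcal T$ \textit{adapted} if:
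\begin{itemize}
\item Its general point is the Jacobian of a smooth curve
\item It has a branch $\tilde Z\subset X_H\times\HH_{g-4}$ whose projection to $X_H$ is nonconstant
\end{itemize}
Adapted subvarieties exist, since the parameter spaces in the proof of Lemma \ref{spread} are algebraic. Choose one for which $\df(Z)$ is minimal.

The image of $N_Z$ in $\Sp(\V)$ is a nontrivial connected normal subgroup of $H$, so it equals $H$. The group $H$ has rank $3$, whereas $\Sp(\U)$ has rank at most $2$. By Goursat's lemma, $N_Z=H\times H'$ and $X_Z=X_H\times X'$. Thus
$$\df(Z)=1+\dim X'-\dim Z .$$

Take $Y\supset Z$ as in Theorem \ref{zp}, with a branch $\tilde Y\supset\tilde Z$. A component of $\tilde Y\cap X_Z$ containing $\tilde Z$ is a branch of an algebraic subvariety. This subvariety is adapted and has the same weakly special closure as $Z$, so it equals $Z$ by minimality. Near a general point $x=(a,b)$ of $\tilde Z$, we therefore have $\tilde Y\cap X_Z=\tilde Z$, and hence
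\begin{equation}\label{fiber}
\dim_x\bigl(\tilde Y\cap(\{a\}\times X')\bigr)=\dim Z-1 .
\end{equation}

Suppose that $N_Y$ contains $\Sp(\V)\times1$. Then $\HH_4\times X'$ lies in the manifold $X_Y$, in which $\tilde Y$ has codimension at most $\df(Z)$. Consequently,
$$\dim_x\bigl(\tilde Y\cap(\HH_4\times X')\bigr)\geq 10+\dim X'-\df(Z)=10+(\dim Z-1).$$
By (\ref{fiber}) and the semicontinuity of fiber dimension, every neighborhood of $x$ in this intersection has an image in $\HH_4$ with nonempty interior. The points of $\tilde Y$ near $x$ are Jacobians of smooth curves. So a very general abelian fourfold is generated by a curve of genus $g\leq 6$, contradicting Theorem \ref{thmgeneral}.

By Lemma \ref{lie}, the group $N_Y$ preserves $\V$ and acts on it through $H$. As $2g\leq 12$, the space $\V$ is the only irreducible summand of dimension $8$ in $\Q^{2g}$. The pair $(\V,H)$ is thus determined by the conjugacy class of $N_Y$, for which there are finitely many possibilities.
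\end{proof}

\appendix

\section{Products on a hyperplane section}\label{castelnuovo}

The arguments here follow Castelnuovo's method \cite[Chapter III]{ACGH}. For birational maps, they are close to results on products of maximum distance separable codes, whose extremal case is treated by Mirandola and Z\'emor \cite{MZ}.

Let $X$ be a space of sections of a line bundle on $C$, of dimension $k\geq 3$. Let $\pi\colon C\to C'$ be the map onto the normalization of the image of $C$ in $\pr(X^*)$. The moving part of a general divisor of $X$ is a sum
$$D=F_1+\dots+F_e$$
of reduced fibers of $\pi$, lying over a hyperplane section of the image. By the uniform position theorem \cite[Chapter III, \S 1]{ACGH}, any $k-1$ points of this hyperplane section are linearly independent, and the monodromy on its $e$ points is the full symmetric group.

Let $Y$ be a nonzero space of sections of any line bundle on $C$, chosen independently of $D$. By monodromy, the rank of the restriction of $Y$ to a union of $j$ of the fibers depends only on $j$. Write this rank as $r_1+\dots+r_j$. Then $r_j$ is the rank, on any one fiber, of the sections vanishing on any $j-1$ others. In particular, $r_1\geq r_2\geq\cdots$ and $\sum_j r_j=\dim Y_D$.

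\begin{lemma}\label{product}
We have
$$\dim X_DY_D\geq(k-2)r_1+\sum_{j=1}^{e-k+2}r_j .$$
If $r_1=1$, this reads $\dim X_DY_D\geq\min(e,\ \dim Y_D+k-2)$.
\end{lemma}

\begin{proof}
We bound from below the rank on $F_j$ of the products vanishing on $F_1,\dots,F_{j-1}$. For $j\leq k-2$, multiply $Y$ by a section of $X$ which vanishes on these fibers and nowhere on $F_j$. This gives rank $r_1$. For $j\geq k-1$, take a section of $X$ which vanishes on $k-2$ of these fibers and nowhere on $F_j$. Multiply it by the sections of $Y$ vanishing on the remaining $j-k+1$ fibers. This gives rank $r_{j-k+2}$. The lemma follows by summing over $j$.
\end{proof}

\begin{lemma}\label{quadrics}
Assume that $\pi$ has degree one. Put $s=k-1=\dim X_D$, and suppose that
$$y=\dim Y_D\geq 2,\qquad \dim X_DY_D=y+\kappa<e .$$
If $c=2s-2-\kappa$ is positive, then
$$\min\bigl(e-y+2,\ \dim X_D^2\bigr)\leq\binom{s+1}{2}-\binom c2 .$$
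\end{lemma}

\begin{proof}
A nonzero element of $X_D$ has at most $s-1$ zeros on $D$, and a nonzero element of $Y_D$ has at most $y-1$. By Lemma \ref{product}, we have $s+y-1<e$. The product of two such elements is therefore nonzero.

Choose $y-2$ points of $D$. The elements of $Y_D$ vanishing there form a pencil $P=\langle a,b\rangle$, which has no common zero on the set $D_0$ of remaining points. The chosen points impose independent conditions on $X_DY_D$, so $\dim X_DP\leq\kappa+2$. The kernel of $X_D\otimes P\to X_DP$ thus contains $c$ independent tensors $x_i\otimes b-x_i'\otimes a$. The matrix of linear forms
$$\begin{pmatrix}x_1&\cdots&x_c\\ x_1'&\cdots&x_c'\end{pmatrix}$$
has rank at most one at each point of $D_0$.

The kernel contains no nonzero decomposable tensor. Hence every nontrivial combination of the columns has independent entries, which says that the matrix is $1$-generic. Its $\binom c2$ maximal minors are then linearly independent in $\Sym^2X_D$ \cite[Theorem 6.4]{Ei}. So $D_0$ imposes at most $\binom{s+1}{2}-\binom c2$ conditions on quadrics. By uniform position, applied to $X\cdot X$, the number of conditions is $\min(e-y+2,\dim X_D^2)$.
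\end{proof}

\end{document}
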